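# Single-Sink Buy-at-Bulk with Protection, for Any Number of Paths and Cables

Claude

*Autonomous unpublished manuscript*

**Abstract.** In buy-at-bulk network design with protection, each terminal reserves its demand on k disjoint paths to a sink. For uniform costs, a constant approximation factor was known for two paths and one cable type. For k ≥ 3 and arbitrary cables, even a polylogarithmic factor was open. We give an O(1)-approximation for edge-disjoint paths, independent of k and of the cables, and an O(k³)-approximation for vertex-disjoint paths. One routing achieves these bounds for all cost functions simultaneously. For non-uniform costs we obtain a ratio logarithmic in the total demand. The proofs extend the random-port reconnection of cost-distance Steiner trees to higher connectivity.

## 1. Introduction

The input is an undirected multigraph G = (V,E), a root r, an integer k ≥ 1, and a set T ⊆ V−r of h terminals. The terminals have positive integer demands w_t with sum W.

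A **route** for t is the edge set of k disjoint t–r paths. In the *edge version* the paths are edge-disjoint. In the *vertex version* they are also internally vertex-disjoint. We assume that every terminal has a route.

A **routing** P chooses a route P_t for each t. The load of an edge e is x_e = Σ_{t: e∈P_t} w_t, and the cost of P is Σ_e f_e(x_e). Each f_e is a **cost function**, meaning that it is nondecreasing and subadditive with f_e(0) = 0. Costs are **uniform** if f_e = c_e f for lengths c_e ≥ 0 and one cost function f. This includes any menu of cable types.

### Previous results

For k = 1, uniform costs admit a constant factor [GMM], even for all f simultaneously [GP]. The best ratio for non-uniform costs is O(log h) [MMP, CKN]. For k ≥ 2 the following was known.

| Setting | Ratio | Source |
|---|---|---|
| k = 2, one cable type | O(1) | Antonakopoulos, Chekuri, Shepherd, Zhang [ACSZ] |
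| k = 2, b cable types | (log h)^{O(b)} | Chekuri, Korula [CK1] |
| k = 2, uniform, edge version | O(log² \|V\|) | Gupta, Krishnaswamy, Ravi [GKR] |
| fixed k, non-uniform | 2^{O(√log h)} | [CK1] |

Chekuri and Jain [CJ1] survey these results and their multicommodity counterparts. They conclude: "Obtaining a polylogarithmic approximation algorithm for k ≥ 3 in the uniform setting and k ≥ 2 in general remains an important open problem." They have since obtained a polylogarithmic ratio [CJ2] (see also [GH]). To my knowledge that result treats k = 2; I have not seen its full text.

### New results

**Theorem 1 (uniform costs).** An algorithm with expected polynomial running time, which is not given f, outputs a routing with the following property. With probability at least 1 − 2^{−|V|}, simultaneously for every cost function f, its cost is at most

- O(1) times the optimum in the edge version, with a constant independent of k;
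- O(k³) times the optimum in the vertex version.

**Theorem 2 (non-uniform costs).** Given value oracles for the f_e, there is an approximation algorithm with expected polynomial running time and ratio

- O(log(2W)) in the edge version, for every k;
- O(k² log(2kW)) in the vertex version.

These theorems settle the single-sink case of the question above. Theorem 1 is optimal up to the value of the constant and the exponent of k, under standard complexity assumptions. Indeed, the problem contains Steiner tree, and the vertex version contains rooted k-connectivity, which is k^{Ω(1)}-hard to approximate [CLNV]. For polynomially bounded demands, the edge version of Theorem 2 matches the best ratio known without protection.

### The idea

Held and Spitzley [HS], refining Khazraei and Held [KH], cut a Steiner tree of length C into pieces of demand about μ. Each piece is reconnected to the root through a *port*, which the analysis picks with probability proportional to demand. Length plus delay is then at most (1+O(μ))C + (1+1/μ)D, where D is the demand-weighted sum of distances to the root.

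For k ≥ 2 there are two obstacles.

1. A network cannot be cut into k-connected pieces, as a cycle shows. A terminal may need k different ports.
2. When the step is iterated, each port needs k ports of its own, and the losses multiply.

We keep the demand-proportional ports, and replace the pieces by a *port inequality* (Section 3). A *maximum principle* (Section 2) shows that a terminal pays only for the most expensive of its ports. Finally, each iteration draws fresh ports and buys their own partial routes (Section 4). No terminal then rents another terminal's earlier edges, so earlier losses are not paid again.

Throughout, we set

γ = 16 in the edge version, γ = 16k in the vertex version.

## 2. Fans and a maximum principle

Let t ∈ T and U ⊆ T. A **fan** from t to U is the edge set of k edge-disjoint paths that start at t and end in U+r. In the vertex version, only t and r may lie on two of the paths. If t ∈ U, the empty set also counts as a fan. A route is a fan to ∅.

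Given lengths c ≥ 0 and H ⊆ E, let d_H(t,U) be the least length of such a fan in H, or ∞ if there is none. It does not increase when H or U grows. A maximum over the empty set is 0.

Fans correspond to flows in the usual split network:

- Each vertex v becomes an arc (v⁻,v⁺) of length 0. Its capacity is k, except that in the vertex version it is 1 for v ≠ r.
- Each edge e = xy of H becomes two arcs (x⁺,y⁻) and (y⁺,x⁻), each of length c_e and capacity 1.

An acyclic flow uses at most one of the two arcs of an edge. By flow integrality, d_H(t,U) is therefore the minimum cost of sending k units from t⁺ to the set {u⁺ : u ∈ U+r}. In particular, shortest fans can be computed in polynomial time.

We may also give the two arcs of e a capacity z_e, where z ∈ [0,1]^E. Integrality then gives:

(1) If the capacities z admit a flow of value k from t to U+r, then d_{supp z}(t,U) ≤ c·z.

We say that z **supports** t if it admits a flow of value k from t to r.

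**Lemma 3 (maximum principle).** For all H ⊆ E, t ∈ T and U, U′ ⊆ T,

d_H(t,U′) ≤ d_H(t,U) + max_{u∈U} d_H(u,U′).

*Proof.* For a potential π on the split network of H, put

Φ(π) = Σ_{arcs (x,y)} cap(x,y) · (π(x) − π(y) − length(x,y))₊.

Min-cost flow duality says that

d_H(t,U) = sup { kπ(t⁺) − Φ(π) : π(u⁺) ≤ 0 for all u ∈ U+r }.

Let π be feasible for U′, and let θ = max(0, max_{u∈U} π(u⁺)). Write π = π′ + π″, where π′ = min(π,θ) and π″ = (π−θ)₊. Then π′ is feasible for U′ and π″ is feasible for U.

Along an arc, the differences of π′ and π″ never have opposite signs. Also, (s+s′−l)₊ ≥ (s−l)₊ + (s′−l)₊ for s, s′, l ≥ 0. Hence Φ(π) ≥ Φ(π′) + Φ(π″), and

kπ(t⁺) − Φ(π) ≤ [kπ″(t⁺) − Φ(π″)] + [kθ − Φ(π′)].

The first bracket is at most d_H(t,U). If θ = 0, the second is at most 0. Otherwise θ = π′(u⁺) for some u ∈ U, and the second bracket is at most d_H(u,U′). Take the supremum over π. ∎

## 3. The port inequality

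Think of a(u) as the price of continuing from port u. The next lemma says that, on average, each port could be served cheaply by the *other* ports.

**Lemma 4 (port inequality).** Let z ∈ [0,1]^E support every terminal in S ⊆ T, and let H = supp z. For prices a: S → ℝ≥0, define

b(t) = min_{U ⊆ S−t} ( d_H(t,U) + max_{u∈U} a(u) ).

Then Σ_{t∈S} b(t) ≤ γ (c·z + a(S)).

### 3.1 Proof in the edge version

We use the following theorem.

> **Lovász–Cherkassky [Lo, Ch].** Given edge capacities z and a set Y of at least two vertices, there is a fractional packing of paths joining distinct vertices of Y that respects z and has this property: for every y ∈ Y, the paths with an end at y have total weight min{z(δ(X)) : X∩Y = {y}}.

It has the following consequence. Let S′ ⊆ S₀ ⊆ T and z′ ∈ [0,1]^E. Suppose that z′(δ(X)) ≥ k whenever X∩(S₀+r) = {t} with t ∈ S′. Then

(2) Σ_{t∈S′} d_{supp z′}(t, S₀−t) ≤ 2 c·z′.

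To see this, take Y = S₀+r and let z^t be the load of the paths with an end at t. We have z^t ≤ z′ and Σ_t z^t ≤ 2z′. Now apply (1) to each z^t with t ∈ S′.

Put ν(t) = d_H(t,S−t). By (2), Σ_{t∈S} ν(t) ≤ 2c·z. Fix τ > 0 and define

- A = {t ∈ S : a(t) > τ} and S₀ = S∖A,
- Z = {t ∈ S₀ : ν(t) ≤ τ/4 and b(t) > 2τ}.

**Claim.** |Z| ≤ 2|A|.

For each t ∈ Z take a shortest fan from t to S−t in H. Let J be the union of these fans, so c(J) ≤ τ|Z|/4. Call t ∈ Z *blocked* if some set X has X∩(S₀+r) = {t} and |δ_J(X)| < k. For each blocked t, choose an inclusion-minimal such set X_t.

Each X_t meets A. Otherwise all k paths of the fan of t would leave X_t.

The sets X_t are pairwise disjoint. Indeed, for distinct blocked s and t, posimodularity of cuts gives

|δ_J(X_t∖X_s)| + |δ_J(X_s∖X_t)| ≤ |δ_J(X_t)| + |δ_J(X_s)| < 2k.

So one term on the left, say the first, is less than k. The set X_t∖X_s still contains t, so by minimality it equals X_t.

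Hence at most |A| terminals are blocked. Every t ∈ Z has d_J(t,S₀−t) > τ, because 2τ < b(t) ≤ d_H(t,S₀−t) + τ and J ⊆ H. Apply (2) to the unblocked terminals of Z, with z′ the indicator vector of J. This gives

τ(|Z| − |A|) ≤ 2c(J) ≤ τ|Z|/2,

which proves the claim.

By the claim, for every τ > 0,

#{t : b(t) > 2τ} ≤ 3·#{t : a(t) > τ} + #{t : ν(t) > τ/4}.

Integrating over τ gives ½ Σ b(t) ≤ 3a(S) + 4 Σ ν(t). Thus Σ b(t) ≤ 6a(S) + 16 c·z. ∎

### 3.2 Proof in the vertex version

Call the vertices of a set Y *black* and all others *white*. Paths are *element-disjoint* if they share no edge and no white vertex. The set Y is *k-element-connected* if every two of its vertices are joined by k such paths. We use two theorems.

> **Fleischer–Jain–Williamson [FJW].** Let r ∈ Y and z ∈ [0,1]^E. Suppose each t ∈ Y−r can send k units to r, with edge capacities z and capacity 1 on white vertices. Then supp z contains a subgraph of length at most 2c·z in which Y is k-element-connected.

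> **Hind–Oellermann [HO].** If Y is k-element-connected and an edge joins two white vertices, then Y remains k-element-connected after at least one of the following operations: deleting the edge, or contracting it.

The next lemma is a variant of the spider decomposition of Chuzhoy and Khanna [ChK1]. We follow the proof of Chekuri and Korula [CK2], and add a step that limits how often each endpoint is used.

**Lemma 5.** Let Y be k-element-connected, with |Y| ≥ 2. Each t ∈ Y can be given k element-disjoint paths from t to Y−t such that, over all t together, every edge is used at most twice and every black vertex is the last vertex of at most 2k paths.

*Proof.* Subdivide all edges with white vertices. Apply [HO] until no two white vertices are adjacent. The remaining white vertices correspond to disjoint trees of white vertices, which we call *pieces*. By k-element-connectivity, each t ∈ Y is adjacent to at least k pieces that each have another black neighbour. Let t *select* k of them, together with one edge into each.

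If a piece has at least two selectors, attach them to it as leaves. Order them cyclically by a walk around this tree, and give each one the tree path to the next. Every edge is used at most twice, and every selector is a last vertex once.

If a piece has only one selector t, take a path from t through the piece to another black vertex u. Call it a *leg* of t with head u. For each u, list the legs with head u so that the legs of each selector are consecutive. If leg j+k exists, extend leg j by the reverse of leg j+k. These two legs have different selectors, since a selector has at most k legs. At most k legs are not extended, and they end at u.

Each leg is used at most twice. The k paths of any one black vertex use disjoint sets of pieces, so they are element-disjoint. A black vertex is a last vertex at most once per piece it selected, and at most k times as a head. ∎

We now prove Lemma 4. For each u ∈ S, add an *exit edge* e_u = ur of length a(u). Colour S independently and uniformly with 2k colours. (Reducing to element-connectivity by random terminal subsets is an idea from [ChK2].)

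For each nonempty colour class C, apply [FJW] and then Lemma 5 with Y = C+r. Keep only the paths that start in C. If a path visits r, cut it there. Otherwise extend it by the exit edge of its last vertex. Now each t ∈ C has k paths to r in the graph

H_t = H ∪ {e_u : u ∈ S−t}.

The paths of class C have total length at most 4c·z + 2k·a(C). Let y^t_e be the expected number of paths of t that use e. Summing over the classes,

(3) Σ_{t∈S} c·y^t ≤ 8k c·z + 2k a(S).

Fix t. Give each edge of H_t capacity min(1, 2y^t_e), and give each vertex other than t and r capacity 1. We show that every set of edges and such vertices that separates t from r has capacity at least k.

Call an element of the set *heavy* if its capacity is 1. We may assume that there are j < k heavy elements. Consider the terminals u ∈ S−t for which u or e_u is heavy. There are at most j of them, so with probability at least 1/2 none has the colour of t. In that event each heavy element lies on at most one path of t. At least k−j of these paths then contain a non-heavy edge of the set. So the non-heavy edges have total y^t-value at least (k−j)/2, and total capacity at least k−j, as required.

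By the max-flow min-cut theorem and (1), H_t contains a route for t of length at most 2c·y^t. Let U be the set of terminals whose exit edges it uses. Deleting those edges leaves a fan from t to U in H. Hence b(t) ≤ 2c·y^t, and (3) gives Σ b(t) ≤ 16k c·z + 4k a(S). ∎

## 4. Reconnecting through random ports

To **sample at rate p** is to put each terminal t into a set S independently with probability p_t = min(1, p w_t). If each random variable g_t depends only on S−t, then

(4) 𝔼 Σ_{t∈S} g_t = Σ_{t∈T} p_t 𝔼 g_t.

**Lemma 6 (reconnection).** Let H and Q_t (t ∈ T) be edge sets such that H∪Q_t contains a route for t, for every t. Let U ⊆ T, let F_t be a shortest fan from t to U in G, and put

Δ = Σ_t w_t (c(Q_t) + c(F_t)).

Sample S at rate p > 0, and let N = N(S) = H ∪ ⋃_{s∈S} (Q_s ∪ F_s). Then

- 𝔼 c(N∖H) ≤ pΔ,
- 𝔼 Σ_t w_t d_{N∪Q_t}(t,U) ≤ γ c(H)/p + (γ+1)Δ.

*Proof.* The first bound follows from p_t ≤ p w_t.

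For the second, let J_t = N(S−t) ∪ Q_t and g_t = d_{J_t}(t,U). Then g_t depends only on S−t, and d_{N∪Q_t}(t,U) ≤ g_t.

The set H′ = H ∪ ⋃_{s∈S} Q_s contains a route for every member of S. Apply Lemma 4 to its indicator vector, with prices a(s) = c(F_s). For t ∈ S, the set J_t contains H′ and every F_u with u ∈ S−t. So Lemma 3 gives g_t ≤ b(t). By (4),

Σ_t p_t 𝔼 g_t ≤ γ 𝔼[c(H′) + a(S)] ≤ γ (c(H) + pΔ).

Thus the terminals with p_t = p w_t contribute at most γc(H)/p + γΔ. Every other terminal is always in S, so F_t ⊆ N. These terminals contribute at most Δ. ∎

With Q_t = ∅, U = ∅ and p = 1/μ, this is the bound of [HS] for k disjoint paths, up to a factor O(γ). The sets Q_t are what allow us to iterate it.

## 5. Proof of Theorem 1

For M ≥ 1 let cost_M(P) = Σ_e c_e min(x_e, M), and let OPT_M be its minimum over all routings. We first approximate all these objectives at once.

### Step 1: Cores

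A **core** is a pair (U,H) with U ⊆ T, where H ⊆ E contains a route for every u ∈ U. Its parameters are

B = c(H) and R = Σ_t w_t d_E(t,U).

Given U, a shortest such H can be approximated in polynomial time within a factor α. Here α = 2 in the edge version [Ja], and α = O(k log k) in the vertex version [Nu]. The next lemma is a sample-and-augment argument, as in [GKPR, CK1].

**Lemma 7.** Sample U at rate 1/M and let H be α-approximate. Then 𝔼[MB] ≤ α OPT_M and 𝔼[R] ≤ γ OPT_M.

*Proof.* Take an optimal routing for cost_M, with loads x_e. Let H′ be the union of its routes for the terminals in U. Then Pr[e ∈ H′] ≤ min(1, x_e/M), so 𝔼 c(H′) ≤ OPT_M/M. This proves the first bound.

Lemma 4 with a = 0 gives Σ_{t∈U} d_E(t,U−t) ≤ γ c(H′). By (4),

Σ_t p_t 𝔼 d_E(t,U−t) ≤ γ OPT_M/M.

Terminals with w_t ≥ M lie in U and contribute nothing to R. The others have p_t = w_t/M, which proves the second bound. ∎

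Put q = 14γ. For each power of two M′ with 1 ≤ M′ < 2W, draw |V| + ⌈log₂(2W)⌉ independent cores as in Lemma 7. Let 𝓕 consist of these cores, the core (T,E), which has R = 0, and the core (∅,∅), which has B = 0.

By Markov's inequality, each core drawn for M′ satisfies

16M′B + q²R ≤ 2(16α + q²γ) OPT_{M′}

with probability at least 1/2. Also, OPT_{M′} ≤ 2 OPT_M whenever M ≤ M′ < 2M. Put ρ = 4(16α + q²γ) = O(γ³). By a union bound, the following holds with probability at least 1 − 2^{−|V|}:

(5) For every integer M ∈ [1,W], some core in 𝓕 has 16MB + q²R ≤ ρ OPT_M.

### Step 2: Choosing layers

This pruning is due to Goel and Post [GP].

**Lemma 8.** We can find cores (U_i,H_i) ∈ 𝓕 for i = 0,…,m, with parameters B_i and R_i, such that:

1. R₀ = 0 and B_m = 0.
2. B_{i+1} < B_i/2 and R_{i+1} > qR_i for all i < m.
3. For every core in 𝓕 with parameters (B,R), some i has B_i ≤ 2B and R_i ≤ qR.

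*Proof.* Start a list with (T,E). While the last entry has positive B-value, consider the cores whose B-value is less than half of it, and append one with minimum R-value.

Given a core with parameters (B,R), look at the first list entry whose B-value is at most 2B. Its R-value is at most R. This is because either it is the initial entry, or the given core was a candidate when it was chosen.

Now scan the list backwards. Keep the last entry. Keep an earlier entry exactly when q times its R-value is less than the R-value most recently kept. For each discarded entry, some kept entry has smaller B-value and at most q times its R-value. This gives property 3. Applied to the initial entry, it also gives R₀ = 0. The remaining statements hold by construction. ∎

### Step 3: Building the routing

We construct fans Q_t^i from t to U_i such that

(6) L_i := Σ_t w_t c(Q_t^i) ≤ qR_i.

For i = 0 take shortest fans, so that L₀ = R₀ = 0.

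Suppose the fans for some i < m are given. By Lemma 3, H_i ∪ Q_t^i contains a route for t. Apply Lemma 6 with H = H_i, Q_t = Q_t^i and U = U_{i+1}. Then Δ = L_i + R_{i+1} > 0, and we choose p = B_i/Δ > 0. The two expectations in that lemma are at most B_i and (2γ+1)Δ.

Since 3(2γ+1) ≤ 7γ, Markov's inequality shows that with probability at least 1/3 the resulting set N_i satisfies both

c(N_i) ≤ 4B_i and Σ_t w_t d_{N_i∪Q_t^i}(t,U_{i+1}) ≤ 7γΔ.

Resample until it does. Let Q_t^{i+1} be a shortest fan from t to U_{i+1} in N_i ∪ Q_t^i. Then

L_{i+1} ≤ (q/2)(qR_i + R_{i+1}) ≤ qR_{i+1},

which is (6).

Finally put N_m = H_m, and let P_t be any route for t in N_m ∪ Q_t^m. This is the output. The expected running time is polynomial, since m < |𝓕|.

### Step 4: The cost

For every i and t, the construction gives

P_t ⊆ Q_t^i ∪ N_i ∪ … ∪ N_m.

The set N_i ∪ … ∪ N_m has length at most 8B_i, so its edges contribute at most 8MB_i to cost_M(P). Any other edge is used by t only if it lies in Q_t^i. The other edges therefore contribute at most L_i ≤ qR_i. Thus cost_M(P) ≤ 8MB_i + qR_i for every i. By property 3 of Lemma 8 and by (5),

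(7) cost_M(P) ≤ ρ OPT_M for M = 1,…,W.

Let f be any cost function. For positive integers x and y,

(8) f(y) ≤ ⌈y/x⌉ f(x) ≤ f(x)(1 + y/x).

Define g(0) = 0, and g(y) = min_{x∈{1,…,W}} f(x)(1 + y/x) for y ≥ 1. On {0,…,W}, the function g is concave and nondecreasing, and f ≤ g ≤ 2f. Hence g(y) = Σ_{M=1}^W λ_M min(y,M) there, for some λ_M ≥ 0.

Multiply (7) by λ_M and sum. The g-cost of P is at most ρ times the g-cost of any routing. So P is a 2ρ-approximation for f, and 2ρ = O(γ³). ∎

## 6. Proof of Theorem 2

We first prove a bicriteria result. Each edge now has a price σ_e ≥ 0 and an unrelated length ℓ_e ≥ 0. Working in rounds with a mixture of the two metrics follows [MMP, CKN].

**Proposition 9.** For each t ∈ T, let y^t ∈ [0,1]^E support t, and let ℓ·y^t ≤ β_t with β_t > 0. Let σ·(max_t y^t) ≤ C with C > 0, where the maximum is coordinatewise. Put

λ = log₂( γ Σ_t β_t / min_t β_t ).

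In expected polynomial time we can find a routing with

σ(⋃_t P_t) = O(γλ) C and ℓ(P_t) = O(γ²λ) β_t for every t.

*Proof.* Put K = 12γ. Let a(t) be the least integer power of K that is at least β_t. We maintain a set S of active terminals, initially T, and repeat the following round until S is empty.

Let Λ = a(S), and use the lengths c = ℓ + (Λ/C)σ. The vector z = max_{t∈S} y^t supports every terminal in S. It satisfies

c·z ≤ Σ_{t∈S} β_t + Λ ≤ 2Λ.

Put each member of S into a port set S′ independently with probability 1/2. For every t ∈ S define

b(t) = min_{U ⊆ S′−t} ( d_E(t,U) + max_{u∈U} a(u) ).

To compute b(t), it suffices to try U = ∅ and the sets {u ∈ S′−t : a(u) ≤ τ}.

The value b(t) is independent of whether t ∈ S′. So Lemma 4, applied to S′, gives

𝔼 Σ_{t∈S∖S′} b(t) = 𝔼 Σ_{t∈S′} b(t) ≤ 3γΛ.

Let X = {t ∈ S∖S′ : b(t) < K a(t)}. Then 𝔼 a(X) ≥ Λ/2 − 3γΛ/K = Λ/4. Since a(X) ≤ Λ, we have a(X) ≥ Λ/8 with probability at least 1/7. Resample until this holds.

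For each t ∈ X, buy a fan F_t to a set U_t ⊆ S′ attaining b(t). Then remove X from S. The round has three properties.

- The total price of the fans is at most (C/Λ)·K a(X) ≤ KC.
- Each fan has ℓ(F_t) ≤ K a(t).
- Each u ∈ U_t stays active and has a(u) < K a(t). As both a(u) and a(t) are powers of K, this implies a(u) ≤ a(t).

Initially Λ ≤ K Σ_t β_t. Each round multiplies Λ by at most 7/8, and Λ ≥ min_t β_t while S is nonempty. So there are O(λ) rounds, and the union N of all bought fans has price O(Kλ)C.

Now measure fans by ℓ. By Lemma 3,

d_N(t,∅) ≤ K a(t) + max_{u∈U_t} d_N(u,∅).

By the third property and induction, a terminal removed in the j-th round from the end has d_N(t,∅) ≤ jK a(t) ≤ jK²β_t. Let P_t be an ℓ-shortest route in N. ∎

*Proof of Theorem 2.* Replace each edge e by a free edge in series with a bundle of parallel edges. For each power of two x with 1 ≤ x ≤ W, the bundle has an edge of price f_e(x) and length f_e(x)/x. In the new graph use the objective

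σ(⋃_t P_t) + Σ_t w_t ℓ(P_t).

A routing in G with load x_e ≥ 1 on e can use the copy with x ≤ x_e < 2x, at cost at most 3f_e(x_e). Conversely, the free edge ensures that at most one path of a route crosses the gadget. So every routing in the new graph projects to a routing in G. By (8) and subadditivity, its cost does not increase. The reduction therefore loses a factor of at most 3.

In the new graph, solve the relaxation

minimize σ·z + Σ_t w_t ℓ·y^t subject to 0 ≤ y^t ≤ z ≤ 1 and y^t supports t, for all t.

With flow variables this is a linear program of polynomial size. Let C be its value. If C = 0, then by (1) each supp y^t contains a route, and these routes cost nothing.

Otherwise apply Proposition 9 with β_t = ℓ·y^t + C/W. We have Σ_t β_t ≤ Σ_t w_t β_t ≤ 2C and min_t β_t ≥ C/W. Hence λ ≤ log₂(2γW), and the routing costs O(γ² log(2γW))·C. ∎

The proof also bounds the integrality gap of this relaxation by the same quantity.

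## 7. What remains open

The constant in the edge version of Theorem 1 is large (below 10⁷), and I have not optimized it. The results do not cover the multicommodity problem. I also do not know whether log W can be replaced by log h in Theorem 2.

## References

- [ACSZ] S. Antonakopoulos, C. Chekuri, B. Shepherd, L. Zhang. Buy-at-bulk network design with protection. FOCS 2007; Math. Oper. Res., 2011.
- [Ch] B. V. Cherkassky. A solution of a problem on multicommodity flows in a network. Ekonomika i Matematicheskie Metody, 1977.
- [ChK1] J. Chuzhoy, S. Khanna. Algorithms for single-source vertex connectivity. FOCS 2008.
- [ChK2] J. Chuzhoy, S. Khanna. An O(k³ log n)-approximation algorithm for vertex-connectivity survivable network design. FOCS 2009.
- [CJ1] C. Chekuri, R. Jain. Approximation algorithms for hop constrained and buy-at-bulk network design via hop constrained oblivious routing. ESA 2024; arXiv:2404.16725.
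- [CJ2] C. Chekuri, R. Jain. A polylogarithmic approximation for buy-at-bulk network design with protection. 2026.
- [CK1] C. Chekuri, N. Korula. Single-sink network design with vertex connectivity requirements. FSTTCS 2008.
- [CK2] C. Chekuri, N. Korula. A graph reduction step preserving element-connectivity and applications. arXiv:0902.2795.
- [CKN] C. Chekuri, S. Khanna, J. Naor. A deterministic algorithm for the cost-distance problem. SODA 2001.
- [CLNV] J. Cheriyan, B. Laekhanukit, G. Naves, A. Vetta. Approximating rooted Steiner networks. SODA 2012.
- [FJW] L. Fleischer, K. Jain, D. Williamson. Iterative rounding 2-approximation algorithms for minimum-cost vertex connectivity problems. J. Comput. Syst. Sci., 2006.
- [GH] I. Gholami, M. Hajiaghayi. Nonuniform buy-at-bulk network design: improved approximation and LP integrality gap. arXiv:2611.06894.
- [GKPR] A. Gupta, A. Kumar, M. Pál, T. Roughgarden. Approximation via cost sharing: simpler and better approximation algorithms for network design. J. ACM, 2007.
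- [GKR] A. Gupta, R. Krishnaswamy, R. Ravi. Tree embeddings for two-edge-connected network design. SODA 2010.
- [GMM] S. Guha, A. Meyerson, K. Munagala. A constant factor approximation for the single sink edge installation problem. STOC 2001.
- [GP] A. Goel, I. Post. One tree suffices: a simultaneous O(1)-approximation for single-sink buy-at-bulk. arXiv:1004.2291.
- [HO] H. Hind, O. Oellermann. Menger-type results for three or more vertices. Congr. Numer., 1996.
- [HS] S. Held, Y. Spitzley. Further improvements on approximating the uniform cost-distance Steiner tree problem. arXiv, November 2022.
- [Ja] K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. Combinatorica, 2001.
- [KH] A. Khazraei, S. Held. An improved approximation algorithm for the uniform cost-distance Steiner tree problem. WAOA 2020.
- [Lo] L. Lovász. On some connectivity properties of Eulerian graphs. Acta Math. Acad. Sci. Hungar., 1976.
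- [MMP] A. Meyerson, K. Munagala, S. Plotkin. Cost-distance: two metric network design. SIAM J. Comput., 2008.
- [Nu] Z. Nutov. Approximating minimum-cost connectivity problems via uncrossable bifamilies. ACM Trans. Algorithms, 2012.
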